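\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\D}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Ree}{Re}
\renewcommand{\bar}{\overline}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Endpoint estimates for planar $p$-harmonic and infinity-harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

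\begin{abstract}
	By theorems of Iwaniec--Manfredi ($p<\infty$) and Xu ($p=\infty$), planar $p$-harmonic functions are smooth to an explicit optimal order $1+\gamma(p)$, where $\gamma(\infty)=1/3$. We prove the corresponding interior estimates for every $p\in(1,\infty]$, together with sharp Sobolev bounds. In particular:
	\begin{itemize}[nosep]
		\item An $\infty$-harmonic function satisfies $[\D u]_{C^{0,1/3}(B(1))}\leq7\osc_{B(2)}u$.
		\item Its Hessian lies in weak $L^{3/2}$ locally, and $|\D u|\in W^{1,q}_{\loc}$ for all $q<3$.
		\item These Sobolev bounds and the $C^{1,\gamma(p)}$ estimate hold for all $p\in[2,\infty]$, with constants independent of $p$.
	\end{itemize}
	The H\"older estimates come from a Rouch\'e-type comparison with Aronsson's solutions, which also gives a short new proof of $C^{1,1/3}$ regularity. The Hessian bound comes from a linear equation satisfied by $\Delta u/|\D u|^2$.
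\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\Omega\subset\RR^2$ be a domain. When $1<p<\infty$, the $p$-harmonic functions in $\Omega$ are the weak solutions of $\dv(|\D u|^{p-2}\D u)=0$. When $p=\infty$, they are the viscosity solutions of $\D^2u(\D u,\D u)=0$. Their regularity is measured by the exponent
\begin{equation}\label{eq:gamma}
	\gamma(p)=\frac16\Big(1+\epsilon+\sqrt{1+14\epsilon+\epsilon^2}\Big),\qquad\epsilon=\frac1{p-1}.
\end{equation}
It decreases in $p$, with $\gamma(2)=1$ and $\gamma(\infty)=1/3$.

Write $1+\gamma(p)=k+\alpha$, with $k$ an integer and $0<\alpha\leq1$. Iwaniec--Manfredi \cite{IM} proved that planar $p$-harmonic functions are $C^{k,\alpha}_{\loc}$ for finite $p$, and that this is optimal when $p\neq2$. For $p=\infty$, Savin \cite{Savin} proved $C^1$ regularity, and Evans--Savin \cite{ES} obtained a small H\"older exponent for the gradient. The optimal $C^{1,1/3}_{\loc}$ regularity was recently established by Xu \cite{Xu}, through a theory of inverse mean curvature flow clusters. It is attained by Aronsson's solution \cite{Ar84}
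\[u_0=|x|^{4/3}-|y|^{4/3}.\]

Neither \cite{IM} nor \cite{Xu} bounds the optimal norm in terms of the size of $u$. Xu asks whether such a bound holds for $p=\infty$, and whether $p$-harmonic functions are $C^{1,1/3}$ uniformly in $p\in[2,\infty]$; see \cite[Remark 1.5(i),(iii)]{Xu}. He proves a $C^{1,1/3}$ estimate for almost linear $\infty$-harmonic functions, and equicontinuity of the gradients for $p\geq3$. Sobral--Teixeira--Urbano \cite{STU} then used compactness to obtain $C^{1,\beta}$ estimates for $2<p\leq\infty$ and all $\beta<\gamma(p)$, with constants depending on $p$ and $\beta$. Oh \cite{Oh} reached $\beta=\gamma(p)$ for $p$ sufficiently close to $2$. Our first theorem reaches the endpoint for all $p\geq2$, and answers both of Xu's questions.

\begin{theorem}\label{thm:holder}
	Suppose $p\in[2,\infty]$, and $u$ is $p$-harmonic in $B(2)\subset\RR^2$. Then
	\[\|\D u\|_{L^\infty(B(1))}+[\D u]_{C^{0,\gamma(p)}(B(1))}\leq C\osc_{B(2)}u,\]
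	where $C$ is an absolute constant. For $p=\infty$ we have $[\D u]_{C^{0,1/3}(B(1))}\leq7\osc_{B(2)}u$.
\end{theorem}

Behind this theorem is an explicit inequality. If $p\in[2,\infty]$, and $u$ is $p$-harmonic with $|\D u|\leq L$ in $B(z_1,d)$, then
\begin{equation}\label{eq:two_point}
	|\D u(z_1)-\D u(z_2)|\leq2L\Big(\frac{3|z_1-z_2|}d\Big)^{\gamma(p)},\qquad\forall\,z_2\in B(z_1,d).
\end{equation}

We next consider second derivatives. Koch--Zhang--Zhou \cite{KZZ} showed that a planar $\infty$-harmonic function has $|\D u|^s\in W^{1,2}_{\loc}$ for all $s>0$, and that its distributional Hessian determinant is a measure. The example $u_0$ suggests the conjectures
\begin{equation}\label{eq:conj}
	u\in W^{2,q}_{\loc}\quad\forall\,q<3/2,\qquad\qquad|\D u|\in W^{1,q}_{\loc}\quad\forall\,q<3;
\end{equation}
see \cite{KZZ} and \cite[Remark 1.5(ii)]{Xu}. To our knowledge, even $u\in W^{2,1}_{\loc}$ was open. We prove \eqref{eq:conj}, with a weak-type bound for the Hessian at the critical exponent.

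\begin{theorem}\label{thm:sobolev}
	Suppose $p\in[2,\infty]$, and $u$ is $p$-harmonic in $B(2)\subset\RR^2$ with $\osc_{B(2)}u\leq1$. Then $\D u$ and $|\D u|^s$ $(s>0)$ belong to $W^{1,1}(B(1))$, and the following hold with constants independent of $p$.
	\begin{enumerate}[label={(\roman*)}, nosep]
		\item $\big|\{z\in B(1):|\D^2u|>\lambda\}\big|\leq C\lambda^{-3/2}$ for all $\lambda>0$.
		\item If $s>1$, then $\big|\{z\in B(1):|\D|\D u|^s|>\lambda\}\big|\leq C(s)\lambda^{-3}$ for all $\lambda>0$.
		\item If $0<s\leq1$ and $1\leq q<\frac6{3-s}$, then $\big\|\D|\D u|^s\big\|_{L^q(B(1))}\leq C(s,q)$.
	\end{enumerate}
\end{theorem}

All three exponents are optimal for $p=\infty$. Indeed, in the region $|y|<|x|$, the quantities $|\D^2u_0|$ and $|\D|\D u_0|^s|$ are comparable to $|y|^{-2/3}$ and $|x|^{(s-2)/3}|y|^{-1/3}$ respectively.

For $1<p<2$, Manfredi--Sobral--Teixeira--Urbano \cite{MSTU} proved interior estimates at orders below $1+\gamma(p)$, and asked about the endpoint. Oh \cite{Oh} settled this for $p$ close to $2$. Our method covers the whole range.

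\begin{theorem}\label{thm:singular}
	Suppose $1<p<2$, and $u$ is $p$-harmonic in $B(2)\subset\RR^2$. With $k+\alpha=1+\gamma(p)$ as above, we have $\|u\|_{C^{k,\alpha}(B(1))}\leq C(p)\|u\|_{L^p(B(2))}$.
\end{theorem}

Let us describe the idea of \eqref{eq:two_point} for $p=\infty$. Translating and rotating $u_0$, and multiplying it by a constant, gives a family of solutions $U$ with four parameters. This is just enough to arrange
\[\D U(z_1)=\D u(z_1),\qquad\D U(z_2)=\D u(z_2).\]
The difference of two solutions has only saddle points, so $z_1$ and $z_2$ are zeros of $\D U-\D u$ with negative index. If \eqref{eq:two_point} failed, then $U$ would be so large that $|\D U|>|\D u|$ on a circle enclosing both points. The total index inside this circle would then be that of $\D U$, namely $-1$, which is a contradiction. We run this argument for finite $p$, where solutions are analytic off a discrete set, and then let $p\to\infty$.

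Counting the saddles of the difference with an explicit solution is a classical device. Finn--Osserman \cite{FO} used it, with Scherk's surface, to bound the curvature of minimal graphs. The Sturmian comparison with caloric polynomials in \cite[Section 8]{Xu} is a parabolic relative. What is particular to our argument is the matching of gradients at two separate points.

For Theorem \ref{thm:sobolev}, we use that $f=\Delta u/|\D u|^2$ solves a linear equation in double divergence form. Applying the operator to a convex function of $f$ produces a perfect square, a divergence, and a term of size $|f|^q$ whose coefficient is positive exactly when $q<3/2$. This controls the Hessian on disks where $|\D u|$ is comparable to a constant. These disks are then summed using \eqref{eq:two_point} and a weighted estimate of the type found in \cite{KZZ}.

\subsection{Organization of the paper; further remarks}

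Section \ref{sec:prelim} lists the classical facts that we use, and describes the comparison solutions. Section \ref{sec:comp} proves Theorems \ref{thm:holder} and \ref{thm:singular}. Sections \ref{sec:hess} and \ref{sec:sum} prove Theorem \ref{thm:sobolev}. None of these proofs relies on \cite{ES, IM, Savin, Xu}.

\begin{remark} {\ }
	\begin{enumerate}[label={(\roman*)}, topsep=1pt, itemsep=-0.5ex]
		\item We do not settle the $C^{1,1/3}$ conjecture in dimensions $n\geq3$. There, a recent preprint \cite{OAI} gives a $C^{1,\alpha}$ estimate with a non-explicit exponent. Our index count does not extend, since saddle points in $\RR^n$ can have indices of both signs.
		\item The list in \cite[Remark 1.5(ii)]{Xu} contains a third statement, that $\log|\D u|\in\operatorname{BMO}_{\loc}$ for nonconstant $u$. This already follows from \cite[Theorem 1.2]{Xu}, which shows that $|\D u|$ is comparable to a power of $|z-z_0|$ near each critical point $z_0$.
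	\end{enumerate}
\end{remark}

\section{Preliminaries and notations}\label{sec:prelim}

We keep the following notation throughout.
\begin{itemize}[topsep=0.5ex, itemsep=-0.6ex]
	\item We identify $\RR^2$ with $\CC$, and write $X^\perp=iX$.
	\item $B(z,r)$ is an open disk, and $B(r)=B(0,r)$.
	\item $\Crit(u)=\{\D u=0\}$.
	\item $C$ is an absolute constant, unless a dependence is indicated.
	\item $\epsilon$ and $\gamma=\gamma(p)$ are as in \eqref{eq:gamma}, with $\epsilon=0$ when $p=\infty$.
	\item $m=1/\gamma\in(0,3]$, and $\mu=\frac{m-1}{m+3}\in(-\frac13,\frac13]$.
\end{itemize}
Thus $m\geq1$ when $p\geq2$, and $|\mu|<1/3$ when $p<\infty$. From \eqref{eq:gamma} we have
\begin{equation}\label{eq:m}
	\epsilon\,m(m+1)=3-m.
\end{equation}

\subsection{\texorpdfstring{$p$}{p}-Harmonic functions}

For $\xi\ne0$ and $\tau=\xi/|\xi|$, set $a(\xi)=\tau\otimes\tau+\epsilon\,\tau^\perp\otimes\tau^\perp$. Away from critical points, the $p$-Laplace equation reads
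\begin{equation}\label{eq:nondiv}
	a_{ij}(\D u)\,\p_{ij}u=0.
\end{equation}

\begin{lemma}[\cite{BI, DiB, Le77, Le83, Ma}]\label{lemma:classical}
	Suppose $1<p<\infty$, and $u$ is nonconstant and $p$-harmonic in a domain $\Omega\subset\RR^2$.
	\begin{enumerate}[label={(\roman*)}, nosep]
		\item $u\in C^1(\Omega)$, and $u$ is a real analytic solution of \eqref{eq:nondiv} in $\Omega\setminus\Crit(u)$.
		\item The map $\p_xu-i\p_yu$ is quasiregular. Hence $\Crit(u)$ is discrete in $\Omega$, and $|\D u|$ satisfies the maximum principle.
		\item If $\Omega=B(2)$, then $|u|+|\D u|\leq C(p)\|u\|_{L^p(B(2))}$ in $B(7/4)$.
	\end{enumerate}
\end{lemma}

\begin{lemma}[\cite{BDM, CEG, Jensen}]\label{lemma:infty}
	Suppose $u$ is $\infty$-harmonic in $\Omega$.
	\begin{enumerate}[label={(\roman*)}, nosep]
		\item In each disk $B\Subset\Omega$, $u$ is the locally uniform limit of a sequence of $p$-harmonic functions with $p\to\infty$.
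		\item $|\D u(z)|\leq\osc_\Omega u\,/\operatorname{dist}(z,\p\Omega)$ wherever $u$ is differentiable.
	\end{enumerate}
\end{lemma}

\subsection{Quasiradial solutions of degree 2}

The analogues of $u_0$ for finite $p$ are the homogeneous solutions studied in \cite{Ar86, IM}. We describe them through the inverses of their gradient maps. For $c\in\CC$ and $\xi=\rho e^{i\theta}$, set
\begin{equation}\label{eq:Z}
	Z_c(\xi)=\rho^m\big(c\,e^{-i\theta}+\mu\,\bar c\,e^{3i\theta}\big).
\end{equation}
Note that $Z_c$ is $\RR$-linear in $c$, and that
\begin{equation}\label{eq:Z_size}
	\tfrac23|c|\,|\xi|^m\leq|Z_c(\xi)|\leq\tfrac43|c|\,|\xi|^m.
\end{equation}

\begin{lemma}\label{lemma:Z}
	Let $\xi_1,\xi_2\in\RR^2$. For all $p\in(1,\infty]$ we have
	\begin{equation}\label{eq:Z_lip}
		|Z_c(\xi_1)-Z_c(\xi_2)|\geq(1-3|\mu|)\,|c|\,\big||\xi_1|^{m-1}\xi_1-|\xi_2|^{m-1}\xi_2\big|.
	\end{equation}
	For all $p\in[2,\infty]$ we have
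	\begin{equation}\label{eq:Z_holder}
		|Z_c(\xi_1)-Z_c(\xi_2)|\geq\frac89|c|\Big(\frac{|\xi_1-\xi_2|}2\Big)^m.
	\end{equation}
	In particular, $Z_c$ is injective whenever $c\ne0$.
\end{lemma}
\begin{proof}
	Assume $\xi_1\ne\xi_2$. Write $\xi_j=\rho_je^{i\theta_j}$, and set
	\[R_j=\rho_j^m,\qquad S=\sin\frac{\theta_1-\theta_2}2,\qquad\delta_n=\big|R_1e^{in\theta_1}-R_2e^{in\theta_2}\big|.\]
	Then $|Z_c(\xi_1)-Z_c(\xi_2)|\geq|c|(\delta_1-|\mu|\delta_3)$, and
	\[\delta_1^2=(R_1-R_2)^2+4R_1R_2S^2,\qquad\delta_3^2=(R_1-R_2)^2+4R_1R_2S^2(3-4S^2)^2.\]
	Hence $\delta_3\leq3\delta_1$, which gives \eqref{eq:Z_lip}.

	Now let $p\geq2$, so that $\mu\geq0$. Denote $R=R_1+R_2$ and $t=\delta_1/R$. We have
	\[9\delta_1^2-\delta_3^2\geq8\big[(R_1-R_2)^2+4R_1R_2S^4\big]\geq8\delta_1^4/R^2,\]
	where the last step is Cauchy--Schwarz together with $R^2=(R_1-R_2)^2+4R_1R_2$. Dividing by $3\delta_1+\delta_3\leq6\delta_1$ gives $3\delta_1-\delta_3\geq\frac43Rt^3$.

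	Set $\vartheta=\frac{3-m}2\in[0,1]$. Then $1-3\mu=\frac{4\vartheta}{m+3}$ and $\mu=\frac{2(1-\vartheta)}{m+3}$. By the weighted AM--GM inequality,
	\[\delta_1-\mu\delta_3=(1-3\mu)\delta_1+\mu(3\delta_1-\delta_3)\geq\frac49R\big[\vartheta t+(1-\vartheta)t^3\big]\geq\frac49Rt^m.\]
	Finally, $m\geq1$ implies $R\geq2^{1-m}(\rho_1+\rho_2)^m$, and also
	\[1-t^2=\frac{4R_1R_2(1-S^2)}{(R_1+R_2)^2}\leq\frac{4\rho_1\rho_2(1-S^2)}{(\rho_1+\rho_2)^2}=1-\frac{|\xi_1-\xi_2|^2}{(\rho_1+\rho_2)^2}.\]
	Thus $Rt^m\geq2^{1-m}|\xi_1-\xi_2|^m$, and \eqref{eq:Z_holder} follows.
\end{proof}

\begin{lemma}\label{lemma:V}
	Suppose $p<\infty$ and $c\ne0$. Then $Z_c$ is an orientation-reversing homeomorphism of $\RR^2$. In $\RR^2\setminus\{0\}$, its inverse $V_c$ is the gradient of a real analytic solution of \eqref{eq:nondiv}.
\end{lemma}
\begin{proof}
	The map $Z_c$ is continuous, injective and proper, hence a homeomorphism of $\RR^2$. Since $|\mu|<1$, its winding number on the unit circle is that of $e^{-i\theta}$. Consider
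	\[\Phi(\xi)=\frac2{m+3}\,\rho^{m+1}\Ree\big(\bar c\,e^{2i\theta}\big).\]
	For $\xi\neq0$ we compute $\D\Phi=e^{i\theta}(\p_\rho\Phi+i\rho^{-1}\p_\theta\Phi)=Z_c$. With $\tau=e^{i\theta}$, we also have
	\[\D^2\Phi(\tau,\tau)=m(m+1)\rho^{-2}\Phi,\qquad\D^2\Phi(\tau^\perp,\tau^\perp)=(m-3)\rho^{-2}\Phi.\]
	By \eqref{eq:Z_lip}, the matrix $\D^2\Phi$ is invertible. So the Legendre transform $U(z)=z\cdot V_c(z)-\Phi(V_c(z))$ is analytic for $z\ne0$, with $\D U=V_c$ and $\D^2U=(\D^2\Phi)^{-1}$. Therefore
	\[a_{ij}(\D U)\,\p_{ij}U=\frac{\D^2\Phi(\tau^\perp,\tau^\perp)+\epsilon\D^2\Phi(\tau,\tau)}{\det\D^2\Phi},\]
	which vanishes by \eqref{eq:m}.
\end{proof}

\section{Two-point comparison and H\"older estimates}\label{sec:comp}

The main result of this section bounds the size of the quasiradial solution that matches $\D u$ at two given points. Note that a large solution corresponds to a small $|c|$.

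\begin{theorem}\label{thm:comp}
	Suppose $p\in(1,\infty]$, and $u$ is $p$-harmonic with $|\D u|\leq L$ in $B(z_1,d)$. Let $z_2\in B(z_1,d)$, denote $\xi_j=\D u(z_j)$, and assume $\xi_1\ne\xi_2$. Then there is a unique $c\in\CC$ with
	\begin{equation}\label{eq:interpolation}
		Z_c(\xi_1)-Z_c(\xi_2)=z_1-z_2,
	\end{equation}
	and it satisfies
	\begin{equation}\label{eq:c_bound}
		|c|\geq\frac{3d}{8L^m}.
	\end{equation}
\end{theorem}

For each $p\geq2$, this theorem implies \eqref{eq:two_point}. Indeed, inserting \eqref{eq:interpolation} and \eqref{eq:c_bound} into \eqref{eq:Z_holder} gives
\[|z_1-z_2|\geq\frac d3\Big(\frac{|\xi_1-\xi_2|}{2L}\Big)^m.\]

The local input for the proof is the analytic case of a theorem of Hartman--Wintner \cite{HW}.

\begin{lemma}\label{lemma:index}
	Suppose $p<\infty$, and $u,U$ are analytic solutions of \eqref{eq:nondiv} near $0$, with $\D u(0)=\D U(0)\ne0$. If $U-u$ is not constant near $0$, then $0$ is an isolated zero of $\D U-\D u$, and its index is negative.
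\end{lemma}
\begin{proof}
	Write $w=U-u=w(0)+P+O(|z|^{N+1})$, where $P\ne0$ is a homogeneous polynomial of degree $N\geq2$. Subtracting the two equations gives
	\[a_{ij}(\D U)\,\p_{ij}w=\big[a_{ij}(\D u)-a_{ij}(\D U)\big]\p_{ij}u=O(|z|^{N-1}).\]
	The terms of degree $N-2$ show that $a_{ij}(\D u(0))\p_{ij}P=0$. So $P\circ A$ is a harmonic polynomial, where $A=a(\D u(0))^{1/2}$ is positive definite. Hence $\D P$ vanishes only at $0$, with index $1-N$. The same holds near $0$ for $\D w=\D P+O(|z|^N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp} for $p<\infty$] {\ }

	By Lemma \ref{lemma:Z}, the $\RR$-linear map $c\mapsto Z_c(\xi_1)-Z_c(\xi_2)$ from $\CC$ to $\CC$ is injective; this holds for $p=\infty$ as well. So \eqref{eq:interpolation} has a unique solution $c\ne0$, which depends continuously on $z_j$, $\xi_j$ and $m$. Since $\Crit(u)$ is discrete, we may move $z_1,z_2$ and decrease $d$ by arbitrarily small amounts, and thus assume $\xi_1,\xi_2\ne0$.

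	Suppose that \eqref{eq:c_bound} fails. Choose $r$ with $\frac83|c|L^m<r<d$, and set
	\[D=B(z_1,r),\qquad b_0=z_1-Z_c(\xi_1)=z_2-Z_c(\xi_2).\]
	By \eqref{eq:Z_size} we have $|z_j-b_0|\leq\frac43|c|L^m$ for $j=1,2$. Hence $z_2\in D$, and every $b$ close to $b_0$ satisfies
	\[b\in D,\qquad|z-b|>\tfrac43|c|L^m\quad\forall\,z\in\p D.\]
	For such $b$, consider the continuous vector field
	\[X_b(z)=V_c(z-b)-\D u(z).\]
	By \eqref{eq:Z_size} again, $|V_c(z-b)|>L\geq|\D u(z)|$ on $\p D$. So $X_b$ has no zero on $\p D$, and has the same winding number there as $V_c(\,\cdot-b)$. Lemma \ref{lemma:V} gives
	\begin{equation}\label{eq:degree}
		\deg(X_b,D,0)=-1.
	\end{equation}

	At a zero $z\ne b$ of $X_b$ we have $\D u(z)=V_c(z-b)\ne0$. Thus $z$ lies in the connected open set $B(z_1,d)\setminus(\Crit(u)\cup\{b\})$. In this set $X_b$ is analytic, and it is not identically zero since it does not vanish on $\p D$. By Lemma \ref{lemma:index}, \textit{every zero of $X_b$ other than $b$ is isolated and has negative index.}

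	This applies to the zeros $z_1,z_2$ of $X_{b_0}$, which differ from $b_0$ since $\xi_j\neq0$. Zeros of nonzero index persist under small perturbations, so $X_b$ has at least two zeros in $D$ for all $b$ close to $b_0$. Choose such a $b$ outside $\Crit(u)$. Then $X_b(b)\ne0$, so all the zeros of $X_b$ in $\bar D$ are isolated and have negative index. Hence $\deg(X_b,D,0)\leq-2$, contradicting \eqref{eq:degree}.
\end{proof}

We now know \eqref{eq:two_point} for $2\leq p<\infty$. To pass to the limit we need a gradient bound independent of $p$, and this is also a consequence of \eqref{eq:two_point}. Fix $\sigma=2^{-14}$.

\begin{lemma}\label{lemma:harnack}
	Suppose $2\leq p<\infty$, and $u$ is $p$-harmonic in $B=B(z,\ell)$.
	\begin{enumerate}[label={(\roman*)}, nosep]
		\item If $|\D u|\leq2|\D u(z)|$ in $B$, then $|\D u-\D u(z)|\leq\frac14|\D u(z)|$ in $\bar{B(z,\sigma\ell)}$.
		\item $|\D u(z)|\leq C\ell^{-1}\osc_Bu$.
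	\end{enumerate}
\end{lemma}
\begin{proof}
	(i) follows from \eqref{eq:two_point}, since $4(3\sigma)^\gamma\leq4(3\sigma)^{1/3}\leq1/4$.

	(ii) Shrinking $B$, we may assume $u\in C^1(\bar B)$. We may also assume that $u$ is nonconstant. Let $\delta$ be the distance to $\p B$, and let $z_1\in B$ maximize $\delta|\D u|$. Then (i) applies in $B(z_1,\delta(z_1)/2)$. Integrate $\D u$ along the diameter of $B(z_1,\sigma\delta(z_1)/2)$ parallel to $\D u(z_1)$. This gives
	\[\osc_Bu\geq\tfrac34\sigma\,\delta(z_1)|\D u(z_1)|\geq\tfrac34\sigma\ell\,|\D u(z)|.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp} for $p=\infty$] {\ }

	Let $u_p\to u$ be as in Lemma \ref{lemma:infty}(i). By Lemma \ref{lemma:harnack}(ii) and \eqref{eq:two_point}, the gradients $\D u_p$ are locally bounded in $C^{0,1/3}$, uniformly in $p$. So every planar $\infty$-harmonic function is $C^1$, and
	\begin{equation}\label{eq:C1_conv}
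		u_p\to u\qquad\text{in}\ \ C^1_{\loc}.
	\end{equation}
	Fix $d'$ with $|z_1-z_2|<d'<d$. Take the approximation in a disk slightly larger than $B(z_1,d')$, and apply the theorem to $u_p$ in $B(z_1,d')$. The solutions of \eqref{eq:interpolation} for $u_p$ converge to the solution $c$ for $u$. Hence $|c|\geq3d'/(8L^3)$, and we let $d'\nearrow d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:holder}] {\ }

	Let $L=\sup_{B(5/4)}|\D u|$. We have $L\leq C\osc_{B(2)}u$ by Lemma \ref{lemma:harnack}(ii) if $p<\infty$, and $L\leq\frac43\osc_{B(2)}u$ by Lemma \ref{lemma:infty}(ii) if $p=\infty$. For $z_1,z_2\in B(1)$ it holds
	\[|\D u(z_1)-\D u(z_2)|\leq2L\big(12|z_1-z_2|\big)^\gamma.\]
	This is \eqref{eq:two_point} with $d=1/4$ when $|z_1-z_2|<1/4$, and is trivial otherwise. The constant for $p=\infty$ is $\frac83\cdot12^{1/3}<7$.
\end{proof}

\begin{remark}
	For $p=\infty$ and $c>0$, the inverse of $Z_c$ is $(3/4c)^{1/3}(x^{1/3},-y^{1/3})$, a multiple of $\D u_0$. Other values of $c$ give rotations of it. So in the setting of \eqref{eq:two_point} with $p=\infty$, Theorem \ref{thm:comp} also yields
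	\[\big||\D u(z_1)|^2-|\D u(z_2)|^2\big|\leq L^2\big(4|z_1-z_2|/d\big)^{2/3}.\]
	The exponent $2/3$ for $|\D u|$ was obtained away from critical points in \cite[Section 8]{Xu}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:singular}] {\ }

	In this proof, constants depend on $p$. By Lemma \ref{lemma:classical}(iii), we may assume that $u$ is nonconstant with $|u|+|\D u|\leq1$ in $B(7/4)$. Set $\zeta=|\D u|^{m-1}\D u$. Theorem \ref{thm:comp} with $d=1/4$ and \eqref{eq:Z_lip} show that $\zeta$ is $\Lambda$-Lipschitz in $B(3/2)$, for some $\Lambda=\Lambda(p)\geq1$. Denote $r(z)=|\zeta(z)|/(2\Lambda)\leq1/2$, so that $|\D u|=(2\Lambda r)^\gamma$.

	For $z\in B(1)\setminus\Crit(u)$, consider
	\[v(y)=\frac{u(z+r(z)y)-u(z)}{r(z)|\D u(z)|},\qquad y\in B(1).\]
	The field $|\D v|^{m-1}\D v$ is $\frac12$-Lipschitz, and its length lies in $[\frac12,\frac32]$. Hence $\D v$ is $C$-Lipschitz with $C^{-1}\leq|\D v|\leq C$. Schauder estimates for \eqref{eq:nondiv} then bound the derivatives of $v$ in $B(1/2)$. Scaling back, we get
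	\begin{equation}\label{eq:schauder}
		|\D^ju|\leq C\,r(z)^{k+\alpha-j}\qquad\text{in}\ \ B(z,r(z)/2),\qquad1\leq j\leq k+1.
	\end{equation}
	So for $1\leq j\leq k$, the derivative $\D^ju$ is bounded and tends to $0$ at each critical point. As these points are isolated, $u\in C^k(B(1))$, with $|\D^ku|\leq Cr^\alpha$.

	Let $z,z'\in B(1)$ with $r(z)\geq r(z')$. If $|z-z'|<r(z)/2$, then \eqref{eq:schauder} bounds $|\D^ku(z)-\D^ku(z')|$ by $Cr(z)^{\alpha-1}|z-z'|$. Otherwise we bound it by $Cr(z)^\alpha$. In both cases it is at most $C|z-z'|^\alpha$.
\end{proof}

\section{Hessian estimates away from critical points}\label{sec:hess}

This section treats solutions whose gradient has length comparable to $1$.

\begin{theorem}\label{thm:local}
	Suppose $2\leq p<\infty$, and $u$ is $p$-harmonic with $\frac12\leq|\D u|\leq2$ in $B(2)$. Then for all $\lambda>0$ we have
	\[\big|\{z\in B(1):|\D^2u|>\lambda\}\big|\leq C\lambda^{-3/2},\qquad\big|\{z\in B(1):|\D|\D u||>\lambda\}\big|\leq C\lambda^{-3}.\]
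\end{theorem}

We first set up some identities, which hold for any $p$-harmonic function ($2\leq p<\infty$) outside its critical set. Write $\D u=\rho\tau$, where $\rho=|\D u|$ and locally $\tau=e^{i\theta}$. Set
\[\nu=\tau^\perp,\qquad\kappa=\p_\tau\theta,\qquad\omega=\p_\nu\theta,\qquad J=\kappa^2+\epsilon\omega^2.\]
So $\kappa$ is the curvature of the streamlines, and $\omega$ is that of the level curves. We have
\[\dv\tau=\omega,\qquad\dv\nu=-\kappa,\qquad\dv(\tau\otimes\tau)=\omega\tau+\kappa\nu,\]
where the divergence of a matrix is taken row by row. The equations $\dv(\rho\nu)=0$ and $\dv(\rho^{p-1}\tau)=0$ become
\begin{equation}\label{eq:drho}
	\p_\nu\rho=\rho\kappa,\qquad\p_\tau\rho=-\epsilon\rho\omega.
\end{equation}
Using the frame $(\tau,\nu)$ and $\epsilon\leq1$, we get
\begin{equation}\label{eq:hessian}
	\D^2u=\rho\begin{pmatrix}-\epsilon\omega&\kappa\\\kappa&\omega\end{pmatrix},\qquad|\D\rho|^2\leq\rho^2J=-\det\D^2u.
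\end{equation}
The fields $\D^\perp\theta=\kappa\nu-\omega\tau$ and $\D^\perp\log\rho=-\kappa\tau-\epsilon\omega\nu$ are divergence-free. Hence
\begin{equation}\label{eq:codazzi}
	\p_\nu\kappa-\kappa^2=\p_\tau\omega+\omega^2,\qquad\p_\tau\kappa+\kappa\omega=-\epsilon(\p_\nu\omega-\kappa\omega).
\end{equation}

Write $a=a(\D u)=\epsilon I+(1-\epsilon)\tau\otimes\tau$, and define
\[\cL^*h=\p_{ij}(a_{ij}h),\qquad f=\frac{\Delta u}{|\D u|^2}=(1-\epsilon)\frac\omega\rho.\]
For $p=2$, Talenti \cite{Ta} observed that $\omega/\rho$ and $\kappa/\rho$ are conjugate harmonic functions. For other $p$, a first order system for the two curvatures was used by Alessandrini \cite{Al}; see also \cite{Ad}. We need this system in the following form.

\begin{lemma}\label{lemma:adjoint}
	We have $\cL^*f=0$ and $\cL^*1=2\dv(f\D u)$.
\end{lemma}
\begin{proof}
	Note that $\dv a=(1-\epsilon)(\omega\tau+\kappa\nu)=2f\D u+(1-\epsilon)\D^\perp\theta$, which gives the second identity. By \eqref{eq:drho} and then \eqref{eq:codazzi},
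	\[\begin{aligned}
		\rho\dv\Big(\frac\omega\rho\,a\Big)&=\big(\p_\tau\omega+\omega^2\big)\tau+\big(\epsilon(\p_\nu\omega-\kappa\omega)+(1-\epsilon)\kappa\omega\big)\nu\\
		&=\big(\p_\nu\kappa-\kappa^2\big)\tau-\big(\p_\tau\kappa+\epsilon\kappa\omega\big)\nu=-\rho\,\D^\perp\Big(\frac\kappa\rho\Big).
	\end{aligned}\]
	Dividing by $\rho$ and taking the divergence gives the first identity.
\end{proof}

The next inequality is the main step.

\begin{lemma}\label{lemma:square}
	Let $\Psi\in C^\infty(\RR)$ be convex, and set
	\[E(t)=\Psi(t)-t\Psi'(t),\qquad K(t)=\int_0^tr^2\Psi''(r)\,dr,\qquad g(t)=2K(t)-2tE(t).\]
	Then
	\begin{equation}\label{eq:square}
		\cL^*\big(\Psi(f)\big)+\dv\big(g(f)\D u\big)\geq2\rho^2f\big(K(f)-2fK'(f)\big).
	\end{equation}
\end{lemma}
\begin{proof}
	Denote $T=\rho^{-1}\p_\tau f$. Since $\Delta u=\rho^2f$, any smooth function $h$ satisfies
	\[\dv\big(h(f)\D u\big)=\rho^2\big(h'(f)T+fh(f)\big).\]
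	In particular $\cL^*1=2\rho^2(T+f^2)$. Also, $a(\D f,\D f)\geq\rho^2T^2$. The chain rule and Lemma \ref{lemma:adjoint} give
	\[\cL^*\big(\Psi(f)\big)=\Psi'\cL^*f+\Psi''a(\D f,\D f)+E\,\cL^*1\geq\rho^2\big[\Psi''T^2+2ET+2f^2E\big].\]
	Since $g'=4t^2\Psi''-2E$, we have
	\[\dv\big(g(f)\D u\big)=\rho^2\big[4f^2\Psi''T-2ET+2fK-2f^2E\big].\]
	The two right-hand sides add up to $\rho^2\big[\Psi''(T+2f^2)^2+2fK-4f^2K'\big]$.
\end{proof}

If $K(t)=t^{q-1}$ for large $t$, then the right-hand side of \eqref{eq:square} is $2(3-2q)\rho^2f^q$ where $f$ is large. To reach $q=3/2$, we will truncate $t^{1/2}$ at $t=\lambda$. The remaining entries of $\D^2u$ are controlled by the infinitesimal form of Theorem \ref{thm:comp}:

\begin{lemma}\label{lemma:det}
	Under the assumptions of Theorem \ref{thm:local}, we have $J\leq C(|\kappa|+|\omega|)$ in $B(1)$.
\end{lemma}
\begin{proof}
	Fix $z_1\in B(1)$ with $J(z_1)\neq0$. Denote $\xi=\D u(z_1)$ and $H=\D^2u(z_1)$, so $H$ is invertible by \eqref{eq:hessian}. For small $h>0$, there is a point $z_2=z_1+hH^{-1}\xi+o(h)$ with $\D u(z_2)=(1+h)\xi$. Theorem \ref{thm:comp} with $d=1$, $L=2$, together with \eqref{eq:Z_size}, gives
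	\[|z_2-z_1|=\big((1+h)^m-1\big)|Z_c(\xi)|\geq h\cdot\frac23\cdot\frac38\cdot4^{-m}\geq\frac h{256}.\]
	Letting $h\to0$, we get $\frac1{256}\leq|H^{-1}\xi|\leq2|H|/|\det H|$. The result follows from \eqref{eq:hessian}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}] {\ }

	If $p\leq3$, then $J\geq\frac12(\kappa^2+\omega^2)$. Lemma \ref{lemma:det} then gives $|\D^2u|\leq C$ in $B(1)$, and the theorem follows. Now assume $p\geq3$, so that $|\omega|\leq4|f|$. Lemma \ref{lemma:det} implies $|\kappa|\leq C(1+|\omega|)$, and then
	\[|\D^2u|+|\D\rho|^2\leq C(1+|f|)\qquad\text{in}\ \ B(1).\]
	Thus it suffices to prove
	\begin{equation}\label{eq:f_weak}
		\big|\{z\in B(1):|f|\geq\lambda\}\big|\leq C\lambda^{-3/2},\qquad\forall\,\lambda\geq4.
	\end{equation}

	\textbf{Step 1.} Choice of $\Psi$. Given $\lambda\geq4$, take a smooth even function $\chi$ which vanishes on $[0,1]\cup[\lambda,\infty)$, equals $1$ on $[2,\lambda/2]$, and is monotone on $[1,2]$ and on $[\lambda/2,\lambda]$. Let $\Psi$ be the even function with
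	\[\Psi''(t)=\tfrac12\chi(t)|t|^{-5/2},\qquad\Psi(0)=\int_0^\infty r\Psi''(r)\,dr\leq1.\]
	For $t>0$ we have
	\[0\leq\Psi'\leq\tfrac13,\qquad0\leq E(t)=\int_t^\infty r\Psi''(r)\,dr\leq t^{-1/2},\qquad0\leq K(t)\leq t^{1/2}.\]
	Hence $|\Psi|$ and $|g|$ are at most $1+|t|$ on $\RR$. Moreover, $2tK'=\chi t^{1/2}$ for $t>0$, so
	\[K(t)-2tK'(t)=-\int_0^t\chi'(r)\,r^{1/2}\,dr\geq\sqrt{\lambda/2}\;\mathbf 1_{\{t\geq\lambda\}}-\sqrt2.\]
	Note that $t(K-2tK')$ is even.

	Let $1\leq r<R\leq3/2$. Multiply \eqref{eq:square} by a standard cutoff function that equals $1$ in $B(r)$ and is supported in $B(R)$, and move all derivatives onto the cutoff. Since $|a|\leq C$, we obtain
	\begin{equation}\label{eq:tail}
		\lambda^{1/2}\int_{B(r)\cap\{|f|\geq\lambda\}}|f|\leq\frac{C_1}{(R-r)^2}\,I(R),\qquad I(R):=\int_{B(R)}(1+|f|),
	\end{equation}
	for an absolute constant $C_1\geq1$.

	\vspace{3pt}

	\textbf{Step 2.} Bound for $I$. Taking $\lambda=(32C_1)^2(R-r)^{-4}$ in \eqref{eq:tail} gives
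	\[I(r)\leq\tfrac1{32}I(R)+C(R-r)^{-4}.\]
	We iterate this along the radii $r_j=\frac32-2^{-j-2}$, $j\geq0$. Since $f$ is smooth in $B(2)$, we know that $I(3/2)<\infty$. Therefore
	\[I(5/4)\leq C\sum_{j\geq0}32^{-j}16^j\leq C.\]
	Now \eqref{eq:tail} with $r=1$ and $R=5/4$ implies \eqref{eq:f_weak}.
\end{proof}

\section{Summation near critical points}\label{sec:sum}

We now prove Theorem \ref{thm:sobolev}. Until the end of that proof we assume that
\begin{equation}\label{eq:normalization}
	2\leq p<\infty,\qquad u\text{ is nonconstant and $p$-harmonic in }B(2),\qquad\rho=|\D u|\leq1.
\end{equation}
The number of critical points in $B(1)$ is not bounded under \eqref{eq:normalization}. The following covering shows that Theorem \ref{thm:local} can nevertheless be summed.

\begin{theorem}\label{thm:cover}
	Assume \eqref{eq:normalization}. Then $B(1)\setminus\Crit(u)$ is covered by countably many disks $B(z_j,r_j)$, with $z_j\in B(1)$ and $r_j\leq1/8$, so that the numbers $\rho_j=\rho(z_j)>0$ satisfy:
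	\begin{enumerate}[label={(\roman*)}, nosep]
		\item $\frac34\rho_j\leq\rho\leq\frac54\rho_j$ in $\bar{B(z_j,2r_j)}$;
		\item $\rho_j^3\leq Cr_j$;
		\item $\sum_j\rho_j^\beta\leq C(\beta)$ for every $\beta>0$.
	\end{enumerate}
\end{theorem}

Item (iii) rests on the next lemma. It is the finite $p$ version of an estimate of Koch--Zhang--Zhou \cite{KZZ}, and related versions appear in \cite{LL} and \cite[Appendix A]{Xu}. We include a proof, since we need small $\beta$ and uniformity in $p$.

\begin{lemma}\label{lemma:kzz}
	Assume \eqref{eq:normalization}. Then $\int_{B(3/2)}|\D\rho^{\beta/2}|^2\leq C(\beta)$ for every $\beta>0$.
\end{lemma}
\begin{proof}
	Outside $\Crit(u)$, consider $Y=-\rho^\beta\D^\perp\theta=\rho^\beta(\omega\tau-\kappa\nu)$. By \eqref{eq:drho},
	\[\dv Y=-\beta\rho^\beta J,\qquad Y=\dv(\rho^\beta\tau\otimes\tau)+\rho^\beta(\beta\epsilon\omega\tau-2\kappa\nu).\]
	Recall that $|\kappa|$ and $|\epsilon\omega|$ are at most $J^{1/2}$. Hence, for $\eta\in C^\infty_c(B(2)\setminus\Crit(u))$,
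	\[\beta\int\rho^\beta J\eta^2=\int Y\cdot\D(\eta^2)\leq\int\rho^\beta|\D^2(\eta^2)|+2(\beta+2)\int\rho^\beta J^{1/2}|\eta|\,|\D\eta|.\]
	By Young's inequality,
	\[\int\rho^\beta J\eta^2\leq C(\beta)\int\rho^\beta\big(|\D\eta|^2+|\eta|\,|\D^2\eta|\big).\]
	This extends to all $\eta\in C^\infty_c(B(2))$. Indeed, the support of $\eta$ contains finitely many critical points. Multiply $\eta$ by a standard cutoff $\chi_\delta$ that vanishes within distance $\delta$ of them and equals $1$ beyond distance $2\delta$. As $\delta\to0$, the integral $\int(|\D\chi_\delta|^2+|\D^2\chi_\delta|)$ stays bounded, while $\rho^\beta\to0$ uniformly on the support of $\D\chi_\delta$. So Fatou's lemma applies. Finally, $|\D\rho^{\beta/2}|^2\leq\frac14\beta^2\rho^\beta J$ by \eqref{eq:hessian}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}] {\ }

	For $z\in B(1)\setminus\Crit(u)$, let $\ell(z)>0$ be the largest $\ell\leq1/8$ such that $\rho\leq2\rho(z)$ in $B(z,\ell)$. By the Vitali covering lemma, we find points $z_j$ so that, with
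	\[\ell_j=\ell(z_j),\qquad r_j=\sigma\ell_j/2,\]
	the disks $B(z_j,r_j)$ cover $B(1)\setminus\Crit(u)$ and the disks $B(z_j,r_j/5)$ are disjoint. Item (i) follows from Lemma \ref{lemma:harnack}(i).

	By disjointness, at most $C$ indices have $\ell_j=1/8$. They satisfy (ii), and contribute at most $C$ to the sum in (iii). From now on we only consider indices with $\ell_j<1/8$. For these, $\rho=2\rho_j$ at some point of $\bar{B(z_j,\ell_j)}$. So \eqref{eq:two_point} with $d=L=1$ gives $\rho_j\leq2(3\ell_j)^{1/3}$, which is (ii).

	Set $F=|\D\rho^{\beta/2}|\,\mathbf 1_{B(3/2)}$. We claim that
	\begin{equation}\label{eq:energy_lower}
		\ell_j\,\rho_j^{\beta/2}\leq C(\beta)\int_{B(z_j,2\ell_j)}F.
	\end{equation}
	By the maximum principle for $\rho$, each circle $\p B(z_j,r)$ with $\ell_j<r<2\ell_j$ contains a point where $\rho\geq2\rho_j$. If each of these circles also contains a point where $\rho\leq\frac32\rho_j$, then we obtain \eqref{eq:energy_lower} by integrating $F$ along the circles. Otherwise, $\rho>\frac32\rho_j$ everywhere on one of the circles, while $\rho\leq\frac54\rho_j$ on $\p B(z_j,\sigma\ell_j)$. Then we obtain \eqref{eq:energy_lower} by integrating $F$ along the radial segments between these two circles. In both cases, only finitely many of the curves meet $\Crit(u)$.

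	Let $MF$ be the Hardy--Littlewood maximal function of $F$. By \eqref{eq:energy_lower}, we have $\rho_j^{\beta/2}\leq C(\beta)\,\ell_j\,MF$ in $B(z_j,r_j/5)$. Squaring and integrating over these disjoint disks gives
	\[\sum_j\rho_j^\beta\leq C(\beta)\int_{\RR^2}(MF)^2\leq C(\beta)\int_{\RR^2}F^2.\]
	Now (iii) follows from Lemma \ref{lemma:kzz}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sobolev}] {\ }

	First assume \eqref{eq:normalization}, and let $B_j=B(z_j,r_j)$ be as in Theorem \ref{thm:cover}. Theorem \ref{thm:local} applies to each function $y\mapsto u(z_j+r_jy)/(r_j\rho_j)$. Scaling back, we obtain
	\[\big|\{z\in B_j:|\D^2u|>\lambda\}\big|\leq Cr_j^2\Big(\frac{\rho_j}{\lambda r_j}\Big)^{3/2}\leq C\lambda^{-3/2}\rho_j^{3/2}.\]
	Since $|\D\rho^s|\leq C(s)\rho_j^{s-1}|\D\rho|$ in $B_j$, we also obtain
	\[\big|\{z\in B_j:|\D\rho^s|>\lambda\}\big|\leq C(s)\,r_j^2\Big(\frac{\rho_j^s}{\lambda r_j}\Big)^3\leq C(s)\lambda^{-3}\rho_j^{3s-3},\]
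	and, for $2\leq q<3$,
	\[\int_{B_j}|\D\rho^s|^q\leq C(s,q)\,r_j^{2-q}\rho_j^{sq}\leq C(s,q)\,\rho_j^{6-(3-s)q}.\]
	The last step in these two lines uses Theorem \ref{thm:cover}(ii).

	In each of the cases (i)--(iii) of Theorem \ref{thm:sobolev}, the final exponent of $\rho_j$ is positive. So we may sum over $j$ by Theorem \ref{thm:cover}(iii), and the three estimates follow. In case (iii) we have $2<\frac6{3-s}\leq3$, and the exponents $q<2$ are covered by H\"older's inequality. The functions $\D u$ and $\rho^s$ are continuous in $B(1)$, and are smooth off a finite set with integrable derivatives. Hence they belong to $W^{1,1}(B(1))$.

	Next, let $p<\infty$ and $\osc_{B(2)}u\leq1$. Lemma \ref{lemma:harnack}(ii) gives $|\D u|\leq C$ in $B(3/2)$. Cover $B(1)$ by a fixed number of disks of radius $1/4$ centered in $B(1)$. After rescaling the double of each disk, we are reduced to \eqref{eq:normalization} or to a constant function.

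	Finally, let $p=\infty$, and take $u_p\to u$ as in \eqref{eq:C1_conv} in the disk $B(7/4)$. The gradients $\D u_p$ are bounded by $C$ in $B(3/2)$ for large $p$, so the estimates hold for $u_p$ as above. Thus $\D^2u_p$ and $\D|\D u_p|^s$ are bounded in $L^{5/4}(B(1))$, and they converge weakly to $\D^2u$ and $\D|\D u|^s$. Item (iii) follows by lower semicontinuity. For $r>1$, a bound $|\{|G|>\lambda\}|\leq C\lambda^{-r}$ for all $\lambda>0$ is equivalent, up to the constant, to
	\[\int_A|G|\leq C|A|^{1-1/r}\qquad\text{for all measurable sets }A.\]
	This condition is preserved under weak limits, which proves (i) and (ii).
\end{proof}

\end{document}
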